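\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\subjclass[2020]{Primary 14J45; Secondary 14E30, 14G15, 14G17}
\keywords{rational points, Witt vectors, log canonical centres}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\MA}{\mathcal{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\mfc}{\mathfrak{c}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfp}{\mathfrak{p}}
\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\rig}{\mathrm{rig}}
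\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Ex}{Ex}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title[Rational points on log canonical Fano varieties]
{Rational points on log canonical Fano varieties over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a log canonical Fano pair over a finite field has a rational point, in every dimension and every characteristic, provided that it admits a log resolution. The same holds for the fibres of log canonical Fano contractions. The point is found on the smallest log canonical centre, whose quasi-resolutions are shown to have no higher Witt vector cohomology. The proof does not use the minimal model program.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

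A \emph{log canonical Fano pair} is a projective log canonical pair $(X,\Delta)$ for which $-(K_X+\Delta)$ is ample. Let us count $X$ itself among its log canonical centres. Over $\mathbb C$, the vanishing theorem of Ambro and Fujino (\cite{Amb03}, \cite{Fuj17}) leads to two basic facts.
\begin{enumerate}
\item[$(1)_0$] There is a log canonical centre $Z$ contained in all the others.
\item[$(2)_0$] If $T$ is a resolution of $Z$, then $H^i(T,\MO_T)=0$ for $i>0$.
\end{enumerate}

This vanishing theorem is not available in positive characteristic. One expects its consequences to survive when $\MO$ is replaced by $W\MO_\Q$, and over a finite field $\F_q$ of characteristic $p$ they produce rational points. For geometrically connected $X$, the following results have been obtained in this way.
\begin{enumerate}
\item[$(1)_p$] A smooth Fano variety has $\#X(\F_q)\equiv 1 \bmod q$ (Esnault \cite{Esn03}).
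\item[$(2)_p$] The same holds for klt Fano pairs of dimension three if $p>5$ (Gongyo--Nakamura--Tanaka \cite{GNT19}).
\item[$(3)_p$] The same holds for $\Q$-factorial log canonical Fano pairs of dimension three if $p>5$. This was deduced by Nakamura \cite{Nak} from the Witt Nadel vanishing theorem of Nakamura and Tanaka \cite{NT20}.
\end{enumerate}
The restrictions in $(2)_p$ and $(3)_p$ come from the minimal model program. In higher dimension, Jovinelly, Lehmann and Riedl \cite{JLR26} have recently proved that globally $F$-regular varieties are rationally chain connected. A log canonical Fano variety need not be of klt type, however, and its resolutions may have nonzero higher Witt vector cohomology. The cone over an abelian variety is an example.

The main result of this paper is an analogue of $(1)_0$ and $(2)_0$ in all dimensions and all characteristics.

\begin{thm}[$=$ Corollary \ref{c-absolute}]\label{i-absolute}
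Let $(X,\Delta)$ be a geometrically connected log canonical Fano pair over $\F_q$ which admits a log resolution. Then the following hold.
\begin{enumerate}
\item There is a log canonical centre $Z$ contained in all the others, and $Z$ is geometrically integral.
\item If $T$ is a resolution or a quasi-resolution of $Z$, then
\[
H^i(T,W\MO_{T,\Q})=0\quad\text{for } i>0,\qquad \#T(\F_q)\equiv 1 \mod q.
\]
\item Every log canonical centre has an $\F_q$-rational point. In particular, $X(\F_q)\neq\emptyset$.
\end{enumerate}
\end{thm}

Theorem \ref{i-absolute} is a special case of a relative statement, which covers extremal contractions and Mori fibre spaces of log canonical pairs.

\begin{thm}[cf.\ Theorem \ref{t-points}]\label{i-relative}
Let $(X,\Delta)$ be a log canonical pair over $\F_q$, and let $f:X\to S$ be a projective morphism of varieties with $f_*\MO_X=\MO_S$ and $-(K_X+\Delta)$ $f$-ample. Let $s\in S(\F_q)$, and assume that $(X,\Delta)$ has a log resolution adapted to $s$ (Setting \ref{s-main}). Then the fibre $X_s$ has an $\F_q$-rational point.
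\end{thm}

Both theorems fail for pairs that are not log canonical, and they fail if ``ample'' is weakened to ``nef and big'' (Remark \ref{r-sharp}). Theorem \ref{i-absolute} has content already for $X=\mathbb P^n$, where it gives a theorem of Chevalley type for the worst singularities of a hypersurface of any degree.

\begin{thm}[$=$ Corollary \ref{c-hyp}]
Let $D\subset\mathbb P^n_{\F_q}$ be a hypersurface of degree $d$ such that $(\mathbb P^n,D)$ has a log resolution. If its log canonical threshold is less than $(n+1)/d$, then the threshold is attained at an $\F_q$-rational point.
\end{thm}

The results fall short of the full expectation in two ways. First, we obtain the congruence for $T$, and not for $X$ itself. Second, we need one log resolution of the given pair. It exists in dimension at most three (\cite{CP08}, \cite{CP09}). The report \cite{Rep26} sketches a proof of resolution in large characteristic and mentions a claimed formal proof in all characteristics; we do not rely on either.

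\subsection{Description of the proof}
Let $V=\Spec R$ be the cone over $X$ with respect to a multiple of $-(K_X+\Delta)$. We study maps to $V$ from a germ of a family of curves with smooth generic fibre. Each branch of the special fibre gives an arc in $V$, and hence a valuation $v_i$. The proof has three parts.
\begin{enumerate}
\item[(A)] We bound the log discrepancies of the $v_i$ (Section \ref{s-degen}).
\item[(B)] We construct one map whose generic fibre meets two prescribed log canonical places (Subsection \ref{ss-initial}).
\item[(C)] We apply (A) to the Frobenius twists of this map (Subsections \ref{ss-unique} and \ref{ss-vanish}).
\end{enumerate}

(A) Suppose that the generic fibre avoids the divisors of positive discrepancy. Then it has many deformations, even if we prescribe contact of arbitrarily high order with log canonical places. By Krull's principal ideal theorem, the special fibre has equally many. This forces $\sum a(v_i)$ to be bounded for a sufficiently generic map, by a constant that does not depend on the order of contact (Theorem \ref{t-degen}).

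(C) Composing with a power of Frobenius leaves the family of curves unchanged, but makes the order of contact large. So the $v_i$ have bounded log discrepancy and vanish to high order on two given centres, which proves Theorem \ref{i-absolute}(1). Next, take both contact points over $Z$. The part of the curve between them then degenerates to a chain of bounded degree in $T$, whose components belong to a fixed finite list. Its end points run through a Frobenius orbit that is dense in $T\times T$. The K\"unneth formula now gives the vanishing.

Several ingredients are borrowed. The use of Frobenius to beat a constant depending on the genus is Mori's \cite{Mor79}. The deformation ring in (A) is in the spirit of the Drinfeld--Grinberg--Kazhdan theorem \cite{Dri02}, and Lemma \ref{l-arc} is a form of the relation between arcs and discrepancies \cite{EMY03}; see \cite{Lan26} for recent bounds on discrepancies by means of arcs. Finding geometrically irreducible subvarieties among log canonical centres goes back to \cite{Kol07} and \cite{HX09}. The passage from coniveau to slopes is Esnault's \cite{Esn03}.

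\section{Preliminaries}

\subsection{Notation}
\begin{itemize}
\item We fix an uncountable algebraically closed field $k\supset\F_q$. A \emph{variety} is an integral separated scheme of finite type over a field.
\item In a \emph{pair} $(X,\Delta)$, the variety $X$ is normal, $\Delta$ is an effective $\Q$-divisor, and $K_X+\Delta$ is $\Q$-Cartier. Singularities of pairs are defined as in \cite{Kol13}.
\item A \emph{divisorial valuation} is a valuation $v=m\cdot\ord_G$, where $G$ is a prime divisor over the variety and $m\in\mathbb Z_{\ge0}$. Its log discrepancy $a(v)$ is $m$ times that of $G$. The trivial valuation is thus allowed.
\item A \emph{quasi-resolution} of a projective variety $Z$ is a surjection $T\to Z$ from a variety $T=T'/G$ that is purely inseparable on function fields, where $T'$ is smooth and projective and $G$ is a finite group (cf.\ \cite{CR12}). Quasi-resolutions exist over perfect fields \cite[Corollary 5.15]{dJ97}.
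\end{itemize}

\subsection{Log canonical centres in a fibre}

\begin{setting}\label{s-main}
Let $f:X\to S$, $\Delta$ and $s$ be as in Theorem \ref{i-relative}. We shrink $S$ so that it is affine. If $\dim S=0$, we replace $X\to S$ by $X\times\mathbb A^1\to\mathbb A^1$ and take $s=0$.

A log resolution \emph{adapted to $s$} is a projective birational morphism $\nu:Y_0\to X$ with $Y_0$ smooth, such that $\mfm_s\MO_{Y_0}=\MO_{Y_0}(-F_0)$ is invertible and $\Ex(\nu)$, $\nu_*^{-1}\Delta$ and $F_0$ are supported in one simple normal crossing divisor. When the original $S$ is a point, any log resolution gives one. We fix such a $\nu$ and write
\[
K_{Y_0}+B_0=\nu^*(K_X+\Delta)+cF_0,
\]
where $c\in\Q_{\ge0}$ is the largest number for which the coefficients of $B_0$ are at most one.

A \emph{centre over $s$} is a subvariety of $X_s\times_{\F_q}k$ which is the centre of a divisor of log discrepancy zero for $(Y_0,B_0)_k$.
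\end{setting}

The centres over $s$ form a nonempty finite set. They are defined over $\overline\F_q$ and are permuted by the Galois group. If the original $S$ is a point, then $c=1$, and they are $X_k$ and the log canonical centres of $(X,\Delta)_k$.

\begin{lem}\label{l-unif}
Let $Y$ be a smooth $k$-variety and $B$ a $\Q$-divisor with simple normal crossing support and coefficients at most one. Let $\mfb\subset H^0(Y,\MO_Y)$ be an ideal which does not vanish identically on $Y$ or on any stratum of $B^{=1}$. Then there is $\eta>0$ such that $a(v)\ge\eta\, v(\mfb)$ for every divisorial valuation $v$ over $Y$.
\end{lem}

\begin{proof}
Choose a nonzero $b\in\mfb$ that vanishes identically on no stratum, and let $M\ge 1$ bound the multiplicities of its restrictions to $Y$ and to the strata. Let $\mfm$ be the ideal of a closed point at which $B^{=1}=\dv(z_1\cdots z_r)$. Then
\[
(z_1\cdots z_r)^{p^e-1}b^{\lfloor (p^e-1)/M\rfloor}\notin\mfm^{[p^e]}\quad\text{for all }e.
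\]
By Fedder's criterion, $(Y,B^{=1}+\frac1{2M}\dv b)$ is $F$-pure, so it is log canonical \cite[Theorem 3.3]{HW02}. The pair $(Y,\Supp B)$ is log canonical as well. Some convex combination of these two boundaries dominates $B+\eta\dv b$ for some $\eta>0$.
\end{proof}

\subsection{Germs of families of curves}\label{ss-germ}

A \emph{coefficient ring} is a ring $O=\kappa[[\pi]]$, where $\kappa\supset k$ is an algebraically closed field. We write $L$ for its fraction field. An \emph{extension} $O\subset O'$ is an injective local $k$-homomorphism of coefficient rings, and we always extend the absolute value of $L$ to $L'$.

A \emph{germ} over $O$ is the complete local ring $\MA$, at a closed point of the special fibre, of a flat $O$-curve of finite type with smooth generic fibre and reduced special fibre. We recall some standard facts.

\begin{enumerate}
\item[(G1)] The ring $\MA$ is a normal domain and $\MA[1/\pi]$ is a Dedekind domain. The normalisation of $\MA/\pi$ is a product $\prod_i\kappa[[\tau_i]]$ indexed by the \emph{branches}. Let $\delta$ be the colength of $\MA/\pi$ in it, and let $\ord_i f$ be the order of $f\in\MA$ on the $i$-th branch. We call $f$ \emph{non-degenerate} if all $\ord_i f$ are finite. In this case $\MA/(f)$ is free over $O$ of rank $N(f):=\sum_i\ord_if$.

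\item[(G2)] If $u$ is a non-degenerate non-unit, then $\MA$ is finite and free over $O[[u]]$. For an $O$-algebra $\Lambda$ we set $\MA_\Lambda:=\MA\otimes_{O[[u]]}\Lambda[[u]]$. If $O\subset O'$ is an extension, then $\MA_{O'}$ is a germ over $O'$ with the same branches and the same $\delta$. When sections $\MA\to O$ are given, we choose $u$ to vanish on them.

\item[(G3)] The Berkovich generic fibre $\Omega$ of $\MA$ is a connected analytic curve, and $\MA$ is the ring of analytic functions on $\Omega$ bounded by one \cite[Theorem 7.4.1]{dJ95}. Outside a compact set, $\Omega$ is a disjoint union of annuli $\{\rho<|\tau_i|<1\}$, one for each branch. Near the $i$-th end we have $|f|=|\tau_i|^{\ord_if}$ if $\ord_if<\infty$; otherwise $|f|$ is bounded away from $1$ there.

\item[(G4)] Remove from $\Omega$ some outer annuli $\{\rho_i\le|\tau_i|<1\}$, where $\rho<\rho_i<1$ and $\rho_i\in|\overline L^\times|$. After a finite extension of $O$, the result is again the generic fibre of a germ. This follows from the correspondence between models of a curve and finite sets of points of type two (\cite{BL85}, \cite{BPR13}, \cite[\S 6.7]{BLR90}).

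\item[(G5)] If $f$ is non-degenerate, then $-\log|f|$ tends to $0$ at the ends of $\Omega$, and its slopes along paths have absolute value at most $N(f)$. Indeed, $f$ is either a unit or a finite map of degree $N(f)$ onto the open unit disc.
\end{enumerate}

\begin{lem}\label{l-chev}
Let $\MA$ be a germ with maximal ideal $\mfm$ and let $a$ be a section. For every $l$ there is $m$ with the following property: for any extension $O\subset O'$, an element of $\MA_{O'}$ that vanishes to order at least $m$ along $a$ lies in $\mfm^l\MA_{O'}$.
\end{lem}

\begin{proof}
Let $\mfp$ be the ideal of $a$. Since $\bigcap_m\mfp^{(m)}=0$, Chevalley's lemma gives $m$ with $\mfp^{(m)}\subset\mfm^l$. The ring $\MA/\mfp^{(m)}$ is finite and free over $O$, so the formation of $\mfp^{(m)}$ commutes with extensions.
\end{proof}

\subsection{A criterion for the vanishing of Witt vector cohomology}

\begin{dfn}
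A variety $T\subset\mathbb P^r_k$ is \emph{isotrivially connected} if there are an integer $N$ and a finite set $\mathcal C$ of two-pointed smooth connected projective $k$-curves such that the following holds for a Zariski dense set of $(t,t')\in (T\times T)(k)$. There are at most $N$ morphisms $\varphi_i:C_i\to T$ of degree at most $N$, with $(C_i,c_i,c_i')\in\mathcal C$, which form a chain from $t$ to $t'$. That is, $\varphi_1(c_1)=t$, $\varphi_i(c_i')=\varphi_{i+1}(c_{i+1})$, and the last marked point maps to $t'$.
\end{dfn}

These chains are parametrised by a $k$-scheme of finite type. Hence two $k$-points that are joined by such a chain over a field $\kappa\supset k$ are joined by one over $k$.

\begin{prop}\label{p-crit}
Let $T=T'/G$ be a geometrically integral variety over $\F_q$, where $T'$ is smooth and projective and $G$ is finite. If $T_k$ is isotrivially connected, then $H^i(T,W\MO_{T,\Q})=0$ for $i>0$ and $\#T(\F_q)\equiv1\bmod q$.
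\end{prop}

\begin{proof}
By \cite[Theorem 1.1]{BBE07}, the Witt vector cohomology of a proper scheme is the part of slope less than one of its rigid cohomology. The congruence follows from the vanishing by \cite[Proposition 6.9]{BBE07}. To prove the vanishing, we may work over $k$.

Let $\alpha\in H^i_\rig(T)$ lie in the part of slope less than one, with $i>0$. There is a smooth variety $W$ parametrising chains whose end point map $(e,e'):W\to T\times T$ is dominant. Each link is a morphism $C\times W\to T$. By the K\"unneth formula, the restrictions to $\{c\}\times W$ and to $\{c'\}\times W$ agree on $H^i_\rig(C\times W)$. Hence $e^*\alpha=e'^*\alpha$.

A general fibre of $e$ dominates $T$ through $e'$, and $e^*\alpha$ vanishes on it. Take a multisection and then an alteration. We get, for each component $T''$ of $T'$, a generically finite surjection $\overline W\to T''$ from a smooth projective variety such that $\alpha$ vanishes on a dense open subset of $\overline W$. Cohomology supported on a proper closed subset of $\overline W$ has slopes at least one \cite[Lemma 2.1]{Esn03}. So $\alpha$ vanishes on $\overline W$, and therefore on $T''$ by Poincar\'e duality. Finally, $W\MO_T$ is the sheaf of $G$-invariants of $W\MO_{T'}$, so $H^i(T,W\MO_{T,\Q})$ injects into $H^i(T',W\MO_{T',\Q})$. Thus $\alpha=0$.
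\end{proof}

\begin{lem}\label{l-orbit}
Let $T$ be a geometrically integral quasi-projective variety over $\F_Q$ with Frobenius endomorphism $\mathrm{Fr}$. If $t\in T(k)$ lies over the generic point of $T$, then $\{\mathrm{Fr}^e(t)\}_{e\ge e_0}$ is dense in $T_k$ for every $e_0$.
\end{lem}

\begin{proof}
As $e_0$ grows, the closures of these sets stabilise to a closed set $C$ with $\mathrm{Fr}(C)=C$. The composite of $\mathrm{Fr}$ and the $Q$-th power automorphism of $k$ is the identity on the space $T_k$. So $C$ is stable under this automorphism, and hence it is defined over $\F_Q$. Since it contains a point over the generic point, $C=T_k$.
\end{proof}

\section{Log discrepancies of degenerating curves}\label{s-degen}

In this section, we prove the bound described in (A). No assumption on the singularities is needed.

\begin{setting}\label{s-degen-set}
Let $V=\Spec R$ be a normal affine $k$-variety of dimension $n$, and let $\mu:Y\to V$ be a projective birational morphism with $Y$ smooth. Let $\mfa\subset R$ be an ideal such that $\mfa\MO_Y=\MO_Y(-F)$ is invertible. Let $B$ be a $\Q$-divisor on $Y$ with
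\[
K_Y+B\sim_\Q cF\quad\text{for some }c\in\Q_{\ge0}.
\]
We write $a(v)$ for log discrepancies with respect to $(Y,B)$, and $P$ for the sum of the components of $B$ with negative coefficient. We make the following choices.
\begin{enumerate}
\item Elements $x_1,\dots,x_n\in R$ forming a separating transcendence basis. Let $J\geq 0$ be the divisor of $dx_1\wedge\dots\wedge dx_n$ on $Y$. Then $J+B=cF+\frac1M\dv h$ for a rational function $h$ and an integer $M>0$.
\item An effective divisor $G$ such that $\MO_Y(-G)$ and $\MO_Y(-G-P)$ are globally generated. Let $\mfc_1\supset\mfc_2$ be the ideals of $R$ formed by their sections.
\item A nonzero $g\in\mfa\cap\mfc_2$ such that $\mu$ is an isomorphism over $V_g$, the open set $V_g$ is disjoint from $\Supp B$, and $x=(x_1,\dots,x_n):V_g\to\mathbb A^n$ is \'etale. Then $h$ is a unit of $R_g$.
\end{enumerate}
\end{setting}

\begin{dfn}\label{d-adm}
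Fix a germ $\MA$ over $O$ with distinct sections $a_1,\dots,a_r$. Fix also components $E_1,\dots,E_r$ of $B^{=1}$, not necessarily distinct, smooth points $y_j\in E_j(L)$, and an integer $m\ge1$.

Let $O\subset O'$ be an extension and $\gamma:R\to\MA_{O'}$ a $k$-algebra homomorphism such that $\gamma(g)$ is non-degenerate. It lifts uniquely to a morphism $\tilde\gamma:\Spec\MA_{O'}[1/\pi]\to Y$. We call $\gamma$ \emph{admissible} if
\begin{enumerate}
\item the image of $\tilde\gamma$ is disjoint from $P$, and
\item $\tilde\gamma(a_j)=y_j$ and $\tilde\gamma^*E_j\ge m\,a_j$ for all $j$.
\end{enumerate}
For each branch we set $v_i(f):=\ord_i\gamma(f)\in\mathbb Z_{\geq 0}\cup\{\infty\}$.
\end{dfn}

\begin{thm}\label{t-degen}
If there is an admissible homomorphism, then there is one for which all $v_i$ are divisorial valuations and
\[
\sum_i a(v_i)\le n\delta+r(n-1).
\]
\end{thm}

The point is that the bound does not involve $m$ or the $y_j$. We first show how derivations bound log discrepancies.

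\begin{lem}\label{l-arc}
Let $\kappa\supset k$ be a field and $\zeta:R\to\kappa[[\tau]]$ a $k$-algebra homomorphism with $\zeta(g)\ne0$. Let $\partial_1,\dots,\partial_n$ be $k$-derivations of $\kappa$, acting on power series coefficientwise, such that $D:=\det(\partial_i\zeta(x_j))\ne0$. Then $v:=\ord_\tau\circ\,\zeta$ is a divisorial valuation, and
\[
\ord_\tau D\ge a(v)+v(J+B).
\]
\end{lem}

\begin{proof}
Since $D\neq0$ and $k$ is perfect, the $\zeta(x_j)$ are algebraically independent. As $x$ is \'etale on $V_g$, the map $\zeta$ is injective and $v$ is a valuation. We may assume that it is not trivial.

Let $Y'\to Y$ be a smooth birational model on which $v$ has a centre. Let $z_1,\dots,z_n$ be \'etale coordinates near the generic point of the centre, and let $J'$ be the divisor of $dx_1\wedge\dots\wedge dx_n$ on $Y'$. The $\partial_i$ do not lower the order of a power series, so the chain rule gives
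\[
\ord_\tau D=v(J')+\ord_\tau\det(\partial_i\zeta(z_j))\ge v(J')+v(z_1).
\]
If the centre is not a divisor, we blow it up near its generic point. This increases $v(J')$ by at least one. Hence the centre becomes a divisor after finitely many steps, and $v$ is divisorial. Taking for $z_1$ an equation of this divisor, we have $v(J')+v(z_1)=a(v)+v(J+B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-degen}]
Among all admissible homomorphisms over all extensions, choose $\gamma$ so that $\sum_i(v_i(g)+v_i(\mfa))$ is minimal. We may assume that $O'=O=\kappa[[\pi]]$. We set
\[
\sigma:=\sum_i\Bigl(c\,v_i(\mfa)+\frac1Mv_i(h)\Bigr).
\]

\setcounter{step}{0}
\begin{step}\label{st1}
We construct a large formal deformation of the generic fibre.
\end{step}

Let $\mathcal T\subset\tilde\gamma^*T_Y$ be the submodule of those $\theta$ such that, for each $j$, $\theta$ vanishes at $a_j$ and its value on a local equation of $E_j$ vanishes there to order at least $m$. Its colength is $r(m+n-1)$. Hence the cokernel of the injection $dx:\mathcal T\to\MA[1/\pi]^n$ has $L$-dimension
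\[
\varrho=\deg\tilde\gamma^*J+r(m+n-1).
\]
Admissibility gives $\deg\tilde\gamma^*B\ge rm$. By (G1), we have $\deg\tilde\gamma^*\dv h=\sum v_i(h)$. Applying (G1) to a general element of $\mfa$, we also have $\deg\tilde\gamma^*F\le\sum v_i(\mfa)$. Therefore
\begin{equation}\label{e-rho}
\varrho\le\sigma+r(n-1).
\end{equation}

Let $u$ be as in (G2). Let $H\subset\MA$ be the $O$-span of the products of $1,u,\dots,u^{\ell-1}$ with a basis of $\MA$ over $O[[u]]$. Then $\MA=H\oplus u^\ell\MA$. By Weierstrass division, $H^n\otimes_O L$ surjects onto the cokernel of $dx$ for large $\ell$. Fix such an $\ell$ with $\ell>n\delta+\varrho$, and a basis $e_1,\dots,e_w$ of $H^n$ over $O$. Set $d:=w-\varrho$.

Let $\Lambda'$ be a local Artinian $L$-algebra with residue field $L$. Consider the deformations $\Spec(\MA\otimes_O\Lambda')\to Y$ of $\tilde\gamma$ which satisfy Definition \ref{d-adm}(2), and for which the pullback of $x$ lies in $\gamma(x)+H^n\otimes_O\Lambda'$. This deformation problem is unobstructed. Indeed, a lift along a small extension exists because $Y$ is smooth and the source is affine. It can be corrected by a section of $\tilde\gamma^*T_Y$ so that (2) holds. It can then be corrected by a section of $\mathcal T$ so that the condition on $x$ holds.

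The tangent space is $dx(\mathcal T)\cap(H^n\otimes L)$, which has dimension $d$. Let $\Sigma:=L[[s_1,\dots,s_d]]$ and $\Sigma_t:=\Sigma/(s_1,\dots,s_d)^t$. We obtain compatible deformations over all $\Sigma_t$. They induce homomorphisms
\[
\gamma_t:R\to\MA\otimes_O\Sigma_t,\qquad \gamma_t(x)=\gamma(x)+\sum\xi_ie_i,
\]
where $\xi_1,\dots,\xi_w$ generate the maximal ideal of $\Sigma$.

Let $\Lambda\subset\Sigma$ be the image of $O[[X_1,\dots,X_w]]\to\Sigma$, $X_i\mapsto\xi_i$. It is a complete local domain containing $O$. The completion of its localisation at the prime $(\xi_1,\dots,\xi_w)$ surjects onto $\Sigma$, and the quotient by this prime is $O$. Hence $\dim\Lambda\ge d+1$.

\begin{step}
The $\gamma_t$ are induced by a homomorphism $\gamma_\Lambda:R\to\MA_\Lambda$.
\end{step}

Let $\Lambda_t$ be the image of $\Lambda$ in $\Sigma_t$. Expand the elements of $\gamma_t(R)$ in the topological $O$-basis of $\MA$ given by (G2). Let $\Lambda''\subset\Sigma_t$ be the $\Lambda_t$-algebra generated by all their coefficients. Since $R$ is finitely generated, $\Lambda''$ lies in an $O$-algebra generated by finitely many nilpotent elements. So it is local and finite over $O$.

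Put $\overline\Lambda{}'':=\Lambda''/(\pi,\xi_1,\dots,\xi_w)$. The two maps $R\to(\MA/\pi)\otimes_\kappa\overline\Lambda{}''$ induced by $\gamma$ and $\gamma_t$ agree on $x$, and they agree modulo nilpotents. As $x$ is \'etale on $V_g$ and $\gamma(g)$ is not a zero divisor in the target, they are equal. Hence $\overline\Lambda{}''=\kappa$, and Nakayama's lemma gives $\Lambda''=\Lambda_t$. Thus $\gamma_t(R)\subset\MA_{\Lambda_t}$. By Chevalley's lemma $\Lambda=\varprojlim\Lambda_t$, and we pass to the limit.

\begin{step}
We construct a new admissible homomorphism $\gamma'$.
\end{step}

Let $\mfq\subset\Lambda$ be a minimal prime of $\pi$. By Krull's theorem,
\[
\dim\Lambda/\mfq\ge d.
\]
Choose a coefficient ring $O'\supset\Lambda$ dominating $\Lambda_\mfq$, and let $\gamma':R\to\MA_{O'}$ be induced by $\gamma_\Lambda$. On the $i$-th branch, $\gamma'$ reduces to a homomorphism
\[
\zeta_i:R\to(\Lambda/\mfq)[[\tau_i]].
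\]
At the closed point of $\Spec\Lambda/\mfq$, it specialises to the reduction of $\gamma$. So $v_i':=\ord_{\tau_i}\circ\,\zeta_i$ satisfies $v_i'\le v_i$ on $R$. In particular, $\gamma'(g)$ is non-degenerate.

We check Definition \ref{d-adm}(1). The surjection
\[
\MA_\Lambda/\gamma_\Lambda(\mfc_2)\MA_\Lambda\to\MA_\Lambda/\gamma_\Lambda(\mfc_1)\MA_\Lambda
\]
is a map of finite $\Lambda$-modules, because $g\in\mfc_2$. The deformations of Step \ref{st1} take values in $Y\setminus P$, so this map becomes an isomorphism over each $\Sigma_t$. It is therefore an isomorphism over $\Sigma$, and so over the fraction field of $\Lambda$. Consequently $\gamma'(\mfc_1)$ and $\gamma'(\mfc_2)$ generate the same ideal of $\MA_{O'}[1/\pi]$, which is (1).

Condition (2) concerns only the formal arc of $\gamma_\Lambda$ at $a_j$, and it is unaffected by extending the field over which this arc is defined. It holds over the fraction field of $\Sigma$. Hence it holds over that of $\Lambda$, and over $L'$.

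Thus $\gamma'$ is admissible. By minimality, $v_i'(g)=v_i(g)$ and $v_i'(\mfa)=v_i(\mfa)$ for all $i$. It follows that $v_i'$ and $v_i$ agree on every element of $R$ that divides a power of $g$, and hence on $h$. Therefore
\begin{equation}\label{e-sigma}
\sum_i\Bigl(c\,v'_i(\mfa)+\frac1Mv'_i(h)\Bigr)=\sigma.
\end{equation}

\begin{step}
The homomorphism $\gamma'$ has the required properties.
\end{step}

Let $\kappa_1$ be the fraction field of $\Lambda/\mfq$. The ring $\Lambda/\mfq$ is the quotient of $\kappa[[X_1,\dots,X_w]]$ by a prime of height at most $\varrho$, whose Jacobian matrix has rank at most $\varrho$ over $\kappa_1$. Hence, as $\partial$ runs through the $\kappa$-derivations of $\kappa_1$, the vectors $\sum(\partial\xi_i)e_i$ form a subspace of $H^n\otimes_O\kappa_1$ of codimension at most $\varrho$. On the $i$-th branch, such a vector equals $\partial\zeta_i(x)$.

Let $\widetilde\MA:=\prod_i\kappa_1[[\tau_i]]$, and let $\mathcal W\subset\widetilde\MA^n$ be the $\widetilde\MA$-module generated by these vectors. Then $\mathcal W+u^\ell\widetilde\MA^n$ has colength at most $n\delta+\varrho<\ell$, so it contains $u^{\ell-1}\widetilde\MA^n$. By Nakayama's lemma, $\mathcal W$ itself has colength at most $n\delta+\varrho$.

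On the $i$-th branch, the colength of $\mathcal W$ is the smallest order of a determinant $\det(\partial_a\zeta_i(x_b))$. By Lemma \ref{l-arc} and \eqref{e-sigma}, the $v_i'$ are divisorial and
\[
\sum_ia(v_i')+\sigma\le n\delta+\varrho.
\]
Together with \eqref{e-rho}, this completes the proof of Theorem \ref{t-degen}.
\end{proof}

\section{The smallest log canonical centre}

Throughout this section, we use Setting \ref{s-main} and extend scalars to $k$.

\subsection{Passing to the cone}\label{ss-cone}

Let $Z_1$ and $Z_2$ be centres over $s$, possibly equal. After blowing up strata, we may assume that $Z_j$ is the image of a component $D_j$ of $B_0^{=1}$.

Choose $N_0>0$ such that $H_0:=-N_0(K_X+\Delta)$ is Cartier, and set
\[
R:=\bigoplus_{i\ge0}H^0(X,iH_0),\qquad V:=\Spec R,\qquad Y:=\Spec_{Y_0}\bigoplus_{i\ge0}\nu^*\MO_X(iH_0).
\]
The natural morphism $\mu:Y\to V$ is projective and birational, and $n:=\dim V\ge2$. Since $f_*\MO_X=\MO_S$, the ideal $\mfm_s\oplus R_{>0}$ is maximal. Let $o\in V$ be the corresponding point.

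Let $\mathrm{pr}:Y\to Y_0$ be the projection and $E_0\subset Y$ the zero section. Put
\[
E_j:=\mathrm{pr}^*D_j\ \ (j=1,2),\qquad B:=\mathrm{pr}^*B_0+\Bigl(1-\frac1{N_0}\Bigr)E_0,\qquad \mfa:=\mfm_sR .
\]
We have $K_Y+E_0\sim\mathrm{pr}^*K_{Y_0}$ and $E_0\sim-\mathrm{pr}^*\nu^*H_0$. Hence $K_Y+B\sim_\Q cF$ for $F=\mathrm{pr}^*F_0$, and we are in Setting \ref{s-degen-set}. We note two facts.
\begin{itemize}
\item As $\Delta\ge0$, the divisor $P$ is $\mu$-exceptional.
\item The coefficient of $E_0$ is less than one. So the strata of $B^{=1}$ are the preimages of those of $B_0^{=1}$.
\end{itemize}
We make the choices of Setting \ref{s-degen-set} over $\overline\F_q$ and compatibly with the grading. In particular, $g$ is homogeneous, and we are free to replace it by a homogeneous multiple.

\subsection{Construction of an admissible homomorphism}\label{ss-initial}

\begin{prop}\label{p-initial}
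There are dense open subsets $D_j^\circ\subset D_j$, defined over $\overline\F_q$, with the following property. Let $p_j\in D_j^\circ(k)$ be distinct points. Then there are a germ $\MA$ over $O=k[[\pi]]$, sections $a_1,a_2$, and points $y_j\in E_j(O)$ reducing to $(p_j,0)$, for which there is an admissible homomorphism $R\to\MA$ with $m=1$.
\end{prop}

\begin{proof}
Choose homogeneous rational functions $z=(z_1,\dots,z_n)$, defined over $\overline\F_q$, which are \'etale coordinates at the generic points of $E_1\cap E_0$ and $E_2\cap E_0$. We require that $z_1$ defines $E_j$ and $z_2$ defines $E_0$ there. Replacing $g$ by a multiple, we may assume that $z$ is regular and \'etale on $V_g$.

Since $g$ is homogeneous, no component of $\dv_Y g$ other than $E_j$ and $E_0$ contains $E_j\cap E_0$. Choose $D_j^\circ$ so that, for $p_j\in D_j^\circ$, the map $z$ is \'etale at $\tilde p_j:=(p_j,0)$, the functions $z_1,z_2$ define $E_j,E_0$ there, and no other component of $\dv_Y g$ passes through $\tilde p_j$. Then $\mu(\tilde p_j)=o$ and $\tilde p_j\notin P$.

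Let $U\subset V$ be the largest open set over which $\mu$ is an isomorphism. It is smooth and disjoint from $\mu(P)$, and its complement has codimension at least two.

\setcounter{step}{0}
\begin{step}
There are a germ $\MA_0$ and a homomorphism $\gamma_0:R\to\MA_0$ such that $\gamma_0(g)$ is non-degenerate, the generic fibre maps to $U$, and for $j=1,2$ the $j$-th branch lifts to an arc through $\tilde p_j$ on which $z_1$ and $z_2$ have order one.
\end{step}

For each $j$, take a curve in $Y$ that is smooth at $\tilde p_j$ and transversal there to $E_j$ and $E_0$. Let $C\subset V$ be the union of their images. Choose a finite-dimensional subspace of the ideal of $C$ that generates this ideal and separates $1$-jets on $V\setminus C$. Let $f_1,\dots,f_{n-1}$ be general members.

By Bertini's theorem, the surface $V':=\{f_1=\dots=f_{n-2}=0\}$ meets $V\setminus U$ in a finite set, and $f_{n-1}:V'\to\mathbb A^1$ is smooth outside a finite set. Moreover, $g$ vanishes on no component of the fibre over $0$. The ring $\widehat\MO_{V,o}$ is a domain, so the punctured spectrum of $\widehat\MO_{V',o}$ is connected by Grothendieck's theorem \cite[XIII, 2.1]{SGA2}. Being regular, it is irreducible.

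Let $\MA_0$ be the normalisation of $(\widehat\MO_{V',o})_{\mathrm{red}}$, viewed over $k[[\pi]]$ through $\pi\mapsto f_{n-1}$. It is a normal local domain with smooth generic fibre. Its special fibre is generically reduced and Cohen--Macaulay, hence reduced. It has the required properties.

\begin{step}
We construct a flow which rescales $z_1$ and $z_2$.
\end{step}

As $z$ is \'etale on $V_g$, there is a unique homomorphism $\Phi:R_g\to R_g[[\lambda]]$ which is the identity modulo $\lambda$ and satisfies
\[
\Phi(z)=\bigl((1+\lambda)z_1,(1+\lambda)z_2,z_3,\dots,z_n\bigr).
\]
Each $\Phi(f)$ is an algebraic power series. By Eisenstein's theorem, the pole orders of its coefficients along $\dv g$ grow at most linearly. So if we substitute $\lambda=g^{M_0}w$ with $M_0$ large, then
\begin{equation}\label{e-flow}
\Phi(f)\in f+gw\,R[[w]]\quad\text{for all } f\in R.
\end{equation}

\begin{step}
We modify $\gamma_0$ by this flow.
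\end{step}

Let $\Omega_0$ be the generic fibre of $\MA_0$. Choose a non-unit $e\in\MA_0$ with $\ord_1e$ and $\ord_2e$ finite and $\ord_ie=\infty$ for the other branches. Let $]\tilde p_j[$ be the set of points of $Y_L^{\mathrm{an}}$ that specialise to $\tilde p_j$. The map $z-z(\tilde p_j)$ identifies it with the open unit polydisc.

By (G3), there is $\rho<1$ such that $\gamma_0$ maps each annulus $\Omega_j:=\{\rho<|\tau_j|<1\}$, $j=1,2$, into $]\tilde p_j[$, with
\[
|z_1|=|z_2|=|\tau_j|,\qquad |\gamma_0(g)^{M_0}e|=|\tau_j|^{n_j}\quad\text{on }\Omega_j
\]
for some $n_j\ge1$. Also, the supremum $\theta$ of $|e|$ on $\Omega_0\setminus(\Omega_1\cup\Omega_2)$ is less than one. After a finite extension of $O$, choose $\varpi\in O$ with $\theta<|\varpi|<1$, and set
\[
w:=e/\varpi,\qquad \lambda:=\gamma_0(g)^{M_0}w,\qquad\rho_j:=|\varpi|^{1/(n_j+1)}.
\]
As $\rho^{n_j}\le\theta<|\varpi|$, we have $\rho<|\varpi|^{1/n_j}<\rho_j<1$. Remove from $\Omega_0$ the annuli $\{\rho_j\le|\tau_j|<1\}$ for $j=1,2$, and call the result $\Omega$. By (G4), we may assume that $\Omega$ is the generic fibre of a germ $\MA$.

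We define $\gamma:\Omega\to V_L^{\mathrm{an}}$ on an open cover.
\begin{itemize}
\item On $\{|w|<1\}$, we obtain $\gamma(f)$ by applying $\gamma_0$ to the coefficients of $\Phi(f)\in R[[w]]$ and summing the series.
\item On $\Omega\cap\Omega_j$ we have $|(1+\lambda)\tau_j|<1$. There we take the map to $]\tilde p_j[$ obtained from $\gamma_0$ by multiplying the first two coordinates by $1+\lambda$.
\end{itemize}
On the overlaps we have $|\lambda|<1$, and the first map is the Taylor expansion in $\lambda$ of the second. So the two agree. All $\gamma(f)$ are bounded by one, and we get a homomorphism $\gamma:R\to\MA$.

Near $\tilde p_j$, the function $g$ is a monomial in $z_1,z_2$ times a unit. So $|\gamma(g)|$ tends to $1$ at the two new ends. At the other ends, $|\gamma(g)|=|\gamma_0(g)|$ by \eqref{e-flow}. Thus $\gamma(g)$ is non-degenerate.

Consider a point of $\{|w|<1\}$. By \eqref{e-flow}, either $\gamma(g)$ is nonzero there, or $\gamma$ and $\gamma_0$ take the same value there. In both cases the point maps to $U$. Since $]\tilde p_j[$ is disjoint from $P$, Definition \ref{d-adm}(1) holds.

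Finally, $1+\lambda$ has a zero $a_j$ on the circle $|\tau_j|=|\varpi|^{1/n_j}$, and we may assume that it is $L$-rational. Its image $y_j$ lies on $E_j$ and reduces to $\tilde p_j$. This gives Definition \ref{d-adm}(2) with $m=1$.
\end{proof}

Let $\F_Q$ be a finite field over which $V$, $Y$, $g$ and the components of $B$ are defined, and let $\mathrm{Fr}$ be the corresponding Frobenius endomorphism.

\begin{prop}\label{p-twist}
Let $\MA$, $a_j$ and $y_j$ be as in Proposition \ref{p-initial}. Let $\mfb\subset R$ be a homogeneous ideal whose zero set in $X$ lies in $X_s$ and contains no centre over $s$. Then there is an integer $N$ such that, for every $e\ge0$, there is a homomorphism $\gamma_e:R\to\MA_{O'}$ which is admissible for $m=Q^e$ and the points $\mathrm{Fr}^e(y_j)$, and satisfies
\[
\sum_iv_i(\mfb)\le N.
\]
\end{prop}

\begin{proof}
The composite of $\Spec\MA\to V$ with $\mathrm{Fr}^e$ is admissible for these data. Apply Theorem \ref{t-degen} to it. By Lemma \ref{l-unif}, any $N\ge\eta^{-1}(n\delta+2n-2)$ will do.
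\end{proof}

\subsection{Existence of a smallest centre}\label{ss-unique}

\begin{thm}\label{t-unique}
There is a centre over $s$ that is contained in all the others. It is the base change of a geometrically integral subvariety $Z\subset X_s$ over $\F_q$.
\end{thm}

\begin{proof}
It is enough to show that $Z_1\cap Z_2$ contains a centre over $s$; the second assertion then follows by Galois descent. Suppose that it does not. Let $I_j\subset R$ be the homogeneous ideal of $Z_j$, and apply Proposition \ref{p-twist} to $\mfb=I_1+I_2$.

The elements of $I_j$ vanish on $E_j$, so those of $\gamma_e(I_j)$ vanish to order at least $Q^e$ along $a_j$. By Lemma \ref{l-chev}, $\gamma_e(\mfb)\subset\mfm^{N+1}\MA_{O'}$ for large $e$. Then $v_i(\mfb)>N$ for every $i$, a contradiction.
\end{proof}

\subsection{Witt vector cohomology of its quasi-resolutions}\label{ss-vanish}

\begin{thm}\label{t-chain}
Let $Z$ be the smallest centre over $s$, and let $Z\dashrightarrow T$ be a dominant rational map over $\F_q$ to a projective variety. Then $T_k$ is isotrivially connected.
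\end{thm}

\begin{proof}
Choose $d$ large and $b_0,\dots,b_r\in R_d$, defined over $\F_q$, whose restrictions to $Z$ define the map $Z\dashrightarrow T\subset\mathbb P^r$. We include among them generators of the ideal sheaf of $Z$ twisted by $dH_0$; this only adds coordinates that vanish on $T$. The zero set of $\mfb:=(b_0,\dots,b_r)$ in $X$ is then a proper subset of $Z$, so it contains no centre over $s$.

We use Subsection \ref{ss-cone} with $Z_1=Z_2=Z$ and $D_1=D_2=:D$. Choose $(p_1,p_2)\in (D\times D)(k)$ generic over $\overline\F_q$. Its image $(t_1,t_2)\in(T\times T)(k)$ is generic as well. Let $N$ and $\gamma_e$ be given by Propositions \ref{p-initial} and \ref{p-twist}. By Lemma \ref{l-orbit}, it suffices to join $\mathrm{Fr}^e(t_1)$ to $\mathrm{Fr}^e(t_2)$, for all large $e$, by chains of a bounded type.

\setcounter{step}{0}
\begin{step}
We define the finite set $\mathcal C$.
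\end{step}

After a finite extension of $O$, made before choosing the $\gamma_e$, there is a semistable modification $\mathcal Y\to\Spec\MA$ in which $a_1$ and $a_2$ meet the special fibre at smooth points lying on exceptional curves. The exceptional locus is connected, so there is a chain of distinct exceptional components from $a_1$ to $a_2$. Mark on the normalisation of each the two points where the chain enters and leaves. Let $\mathcal C$ consist of these two-pointed curves and of $(\mathbb P^1,0,\infty)$.

This chain determines a path $I$ from $a_1$ to $a_2$ in the generic fibre $\Omega$. It is the union of a compact interval $I_0$ of finite length and two segments. The $j$-th segment joins an end point $\xi_j$ of $I_0$ to the point $a_j$ inside an open unit disc. After any extension of $O$, the path $I$ lifts canonically and isometrically.

\begin{step}
For each $e$, we construct a chain of degree at most $N$ in $\mathbb P^r$.
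\end{step}

Let $b$ be a general $k$-linear combination of the $\gamma_e(b_i)$. Then $N(b)=\sum v_i(\mfb)\le N$. After a finite extension of $O'$, there is a semistable modification $\mathcal Y'\to\mathcal Y\times_{\MA}\Spec\MA_{O'}$ on which $\gamma_e(\mfb)$ generates an invertible ideal. We obtain a morphism
\[
\varphi=(\gamma_e(b_0):\dots:\gamma_e(b_r)):\mathcal Y'\to\mathbb P^r .
\]
Since $b$ is general, it vanishes on no component of the special fibre as a section of $\varphi^*\MO(1)$. Its zero divisor is then horizontal of degree at most $N$. Hence $\varphi$ has degree at most $N$ on the exceptional locus of $\mathcal Y'$.

The components of the special fibre of $\mathcal Y'$ that correspond to points of $I$ form a chain from $a_1$ to $a_2$. Each of them is rational or is the strict transform of a member of the chain in $\mathcal Y$. So, with its two marked points, it is a base change of a member of $\mathcal C$. We discard those on which $\varphi$ is constant, which leaves at most $N$ of them. As $\tilde\gamma_e(a_j)=\mathrm{Fr}^e(y_j)$, the two ends of the chain map to $\mathrm{Fr}^e(t_1)$ and $\mathrm{Fr}^e(t_2)$.

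\begin{step}
For large $e$, this chain lies in $T$.
\end{step}

Let $\Psi$ be one of finitely many homogeneous equations of $T$, and let $d'$ be its degree. Put $\psi:=\gamma_e(\Psi(b_0,\dots,b_r))$. It suffices to show that $|\psi|<|b|^{d'}$ at every point of $I$ other than $a_1$ and $a_2$.

By (G5), $|b|\ge\epsilon$ on $I_0$, for some $\epsilon>0$ that depends only on $N$ and $I_0$. The element $\Psi(b_0,\dots,b_r)$ vanishes on $Z$, so $\psi$ vanishes to order at least $Q^e$ along $a_1$ and $a_2$. The maximal ideal of $\MA$ is bounded on $I_0$ by a constant less than one. So Lemma \ref{l-chev} shows that $|\psi|<\epsilon^{d'}$ on $I_0$ for large $e$. This settles $I_0$.

Let $t$ be a coordinate, centred at $a_j$, on the open unit disc containing the $j$-th segment. On this segment we have
\[
|\psi|\le|\psi(\xi_j)|\cdot|t|^{Q^e},\qquad |b|\ge|b(\xi_j)|\cdot|t|^{N},
\]
by the Schwarz lemma and (G5). The required inequality follows as soon as $Q^e\ge d'N$. This completes the proof of Theorem \ref{t-chain}.
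\end{proof}

\begin{thm}\label{t-vanish}
Let $Z$ be the smallest centre over $s$, and let $T\to Z$ be a quasi-resolution over $\F_q$. Then $H^i(T,W\MO_{T,\Q})=0$ for $i>0$, and $\#T(\F_q)\equiv1\bmod q$.
\end{thm}

\begin{proof}
The extension $K(T)/K(Z)$ is purely inseparable. So $T$ is geometrically integral, and a power of its Frobenius endomorphism factors through a dominant rational map $Z\dashrightarrow T$. Apply Theorem \ref{t-chain} and Proposition \ref{p-crit}.
\end{proof}

\section{Application to rational points}

\begin{thm}\label{t-points}
In Setting \ref{s-main}, there is a point of $X_s(\F_q)$ that lies on every centre over $s$.
\end{thm}

\begin{proof}
By Theorem \ref{t-vanish}, a quasi-resolution of the smallest centre has an $\F_q$-rational point. Take its image.
\end{proof}

\begin{cor}\label{c-absolute}
Theorem \ref{i-absolute} holds.
\end{cor}

\begin{proof}
Apply Theorems \ref{t-unique}, \ref{t-vanish} and \ref{t-points} with $S=\Spec\F_q$.
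\end{proof}

\begin{cor}\label{c-hyp}
Let $D\subset\mathbb P^n_{\F_q}$ be a hypersurface of degree $d$ such that $(\mathbb P^n,D)$ has a log resolution, and let $t$ be its log canonical threshold. If $td<n+1$, then $\Nklt(\mathbb P^n,tD)$ has an $\F_q$-rational point.
\end{cor}

\begin{proof}
The pair $(\mathbb P^n,tD)$ is a log canonical Fano pair and is not klt. So its smallest log canonical centre lies in the non-klt locus, and Corollary \ref{c-absolute} applies.
\end{proof}

\begin{rem}\label{r-sharp}
The following log smooth pairs have no rational points.
\begin{enumerate}
\item Let $C$ be a smooth projective geometrically connected curve of genus $g$ with $C(\F_q)=\emptyset$. Let $X=\mathbb P_C(\MO\oplus\mathcal L)$ with $\deg\mathcal L>4g-4$, and let $C_0$ be the negative section. Then $-(K_X+\frac32C_0)$ is ample, but the pair is not log canonical.
\item Let $K$ be the Fermat quartic surface over $\F_5$, which has no rational points. Let $X=\mathbb P_K(\MO\oplus\MO(1))$, and let $\Delta$ be the negative section. Then $(X,\Delta)$ is log canonical and $-(K_X+\Delta)$ is nef and big.
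\end{enumerate}
\end{rem}

\begin{thebibliography}{EMY03}

\bibitem[Amb03]{Amb03} F. Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math. \textbf{240} (2003), 214--233.

\bibitem[BPR13]{BPR13} M. Baker, S. Payne and J. Rabinoff, \emph{On the structure of non-Archimedean analytic curves}, Contemp. Math. \textbf{605} (2013), 93--121.

\bibitem[BBE07]{BBE07} P. Berthelot, S. Bloch and H. Esnault, \emph{On Witt vector cohomology for singular varieties}, Compos. Math. \textbf{143} (2007), 363--392.

\bibitem[BL85]{BL85} S. Bosch and W. L\"utkebohmert, \emph{Stable reduction and uniformization of abelian varieties I}, Math. Ann. \textbf{270} (1985), 349--379.

\bibitem[BLR90]{BLR90} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[CR12]{CR12} A. Chatzistamatiou and K. R\"ulling, \emph{Hodge--Witt cohomology and Witt-rational singularities}, Doc. Math. \textbf{17} (2012), 663--781.

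\bibitem[CP08]{CP08} V. Cossart and O. Piltant, \emph{Resolution of singularities of threefolds in positive characteristic I}, J. Algebra \textbf{320} (2008), 1051--1082.

\bibitem[CP09]{CP09} V. Cossart and O. Piltant, \emph{Resolution of singularities of threefolds in positive characteristic II}, J. Algebra \textbf{321} (2009), 1836--1976.

\bibitem[dJ95]{dJ95} A. J. de Jong, \emph{Crystalline Dieudonn\'e module theory via formal and rigid geometry}, Publ. Math. IH\'ES \textbf{82} (1995), 5--96.

\bibitem[dJ97]{dJ97} A. J. de Jong, \emph{Families of curves and alterations}, Ann. Inst. Fourier \textbf{47} (1997), 599--621.

\bibitem[Dri02]{Dri02} V. Drinfeld, \emph{On the Grinberg--Kazhdan formal arc theorem}, arXiv:math/0203263.

\bibitem[EMY03]{EMY03} L. Ein, M. Musta\c{t}\u{a} and T. Yasuda, \emph{Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. \textbf{153} (2003), 519--535.

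\bibitem[Esn03]{Esn03} H. Esnault, \emph{Varieties over a finite field with trivial Chow group of 0-cycles have a rational point}, Invent. Math. \textbf{151} (2003), 187--191.

\bibitem[Fuj17]{Fuj17} O. Fujino, \emph{Foundations of the minimal model program}, MSJ Memoirs \textbf{35}, 2017.

\bibitem[GNT19]{GNT19} Y. Gongyo, Y. Nakamura and H. Tanaka, \emph{Rational points on log Fano threefolds over a finite field}, J. Eur. Math. Soc. \textbf{21} (2019), 3759--3795.

\bibitem[HW02]{HW02} N. Hara and K.-i. Watanabe, \emph{F-regular and F-pure rings vs.\ log terminal and log canonical singularities}, J. Algebraic Geom. \textbf{11} (2002), 363--392.

\bibitem[HX09]{HX09} A. Hogadi and C. Xu, \emph{Degenerations of rationally connected varieties}, Trans. Amer. Math. Soc. \textbf{361} (2009), 3931--3949.

\bibitem[JLR26]{JLR26} E. Jovinelly, B. Lehmann and E. Riedl, \emph{Globally $F$-regular varieties are rationally chain connected}, arXiv:2611.25068.

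\bibitem[Kol07]{Kol07} J. Koll\'ar, \emph{A conjecture of Ax and degenerations of Fano varieties}, Israel J. Math. \textbf{162} (2007), 235--251.

\bibitem[Kol13]{Kol13} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem[Lan26]{Lan26} A. Landi, \emph{Minimal log discrepancies are lower semicontinuous and bounded}, arXiv:2611.30971.

\bibitem[Mor79]{Mor79} S. Mori, \emph{Projective manifolds with ample tangent bundles}, Ann. of Math. \textbf{110} (1979), 593--606.

\bibitem[Nak]{Nak} Y. Nakamura, \emph{Dual complex of log Fano pairs and its application to Witt vector cohomology}, arXiv:1903.07248.

\bibitem[NT20]{NT20} Y. Nakamura and H. Tanaka, \emph{A Witt Nadel vanishing theorem for threefolds}, Compos. Math. \textbf{156} (2020), 435--475.

\bibitem[Rep26]{Rep26} \emph{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

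\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\end{thebibliography}

\end{document}
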